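\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Cy}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\vel}{\mathsf v}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sn}[1]{[\![#1]\!]}

\begin{document}
\title[Random CMC surfaces and spin diffusion]{Random discrete constant mean curvature surfaces and spin diffusion in the easy-axis magnet}
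\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that spin transport in the integrable easy-axis Landau--Lifshitz magnet in discrete space-time is diffusive at infinite temperature, for every anisotropy and every time step. The spin correlation converges to a heat kernel, and we find the diffusion constant in closed form. The rescaled height function converges to a Brownian motion evaluated at an independent Brownian motion. The proof regards a trajectory as a random discrete constant mean curvature surface and places it in a larger lattice with arbitrary complex labels.
\end{abstract}
\maketitle

\section*{Introduction}
A basic problem of statistical mechanics is to derive diffusion from deterministic and reversible dynamics. For the integrable Heisenberg magnet with an easy axis there is a precise prediction. At zero magnetization the spin correlation should spread like a heat kernel, while the magnetization carried across a bond should have size $t^{1/4}$ and a non-Gaussian law.

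Krajnik, Ilievski, Prosen and Pasquier \cite{KIPP} constructed a classical version of this magnet in discrete space-time, extending the isotropic model of \cite{KP}, and measured its diffusion constant. The anomalous fluctuations were observed numerically in \cite{KIP,KSIP}. The accepted explanation is that a frozen pattern of large domains is pushed back and forth by ballistic excitations \cite{GV,GMVK}. It has been made quantitative for classical and quantum chains in \cite{DBD,BKI,YKBI,KUD}, by arguments that assume a hydrodynamic description.

Exact results concern cellular automata whose rules freeze the pattern \cite{MKP,KSPIP}, and the limit of strong anisotropy \cite{strong}. The closest theorem that we know for a system with continuous variables is that of Aggarwal and Nicoletti \cite{AN} on the fluctuations of currents and quasi-particles in the Toda lattice. For the easy-axis magnet at finite anisotropy we know of no proof even of the order $t^{1/4}$.

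Our method comes from discrete differential geometry. Building on \cite{BP,BS}, Hoffmann, Kobayashi and Ye \cite{HKY} defined extended frames of discrete constant mean curvature (CMC) surfaces on general graphs. Their key step is to allow an arbitrary complex label on each strip, the label being a zero of the determinant of the transition matrix. A trajectory of the magnet is such a frame with two labels. We use the freedom to add any other labels, by the refactorization described in \cite{HSS}.

This freedom serves two purposes. An edge with label $\zeta$ provides an invariant line at the spectral value $\zeta$, and hence a conserved quantity. Paths with many labels can also be tuned so that their mean Lyapunov exponent vanishes on an open set. Subharmonicity, in the spirit of \cite{CS}, then controls their fluctuations.

The results are stated in Section \ref{sc:main}. Section \ref{sc:net} constructs the random frames. Section \ref{sc:euler} proves a central limit theorem for the ballistic modes. Section \ref{sc:frozen} shows that the pattern is frozen and completes the proof.

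\section*{Convention}
Notations:
\begin{align*}
\Cy:\quad&\mbox{the half cylinder of points $\zeta=\theta+ir$, $\theta\in\R/2\pi\Z$, $r>0$}\\
\cL:\quad&\mbox{the operator $\partial_\theta^2+\partial_r^2-V$, where $V=2/r^2$}\\
\alpha_\pm:\quad&\mbox{the points $\pm\tau+i\varrho$, for fixed $\varrho>0$ and $0<\tau<\pi$}\\
\|\cdot\|_k:\quad&\mbox{the $L^k$ norm of a random variable}
\end{align*}
Points of $\Cy$ are called \emph{labels}, and $r$ is the \emph{height}. The coordinate $z=e^{i\zeta}$ maps $\Cy$ to the punctured unit disc, and $z=0$ is the \emph{cusp}. Integrals over $\Cy$ use $d\theta\,dr$. We put $\Cy'=\Cy\setminus\{\alpha_\pm\}$. Constants may depend on $\varrho$ and $\tau$.

\section{Main results}\label{sc:main}
\subsection{The easy-axis magnet as a discrete CMC surface}
For $g\in{\rm SL}_2\mathbb C$ put $\rad g=\log\|g\|^2$, so that $\tr g^*g=2\cosh\rad g$. Let $\Sigma_r$ be the sphere of matrices
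\[
g=\begin{pmatrix}e^{s/2}&w\\0&e^{-s/2}\end{pmatrix},\qquad -r\le s\le r,\qquad |w|^2=2\cosh r-2\cosh s .
\]
These have $\rad g=r$. We call $g$ \emph{uniform} if its law is $ds\,d(\arg w)/4\pi r$. For a label $\mu=\theta+ir$ and $g\in\Sigma_r$ put
\begin{equation}\label{eq:lax}
L(g,\mu;z)=g-ze^{-i\theta}(g^*)^{-1}.
\end{equation}
Its determinant is $(e^r-ze^{-i\theta})(e^{-r}-ze^{-i\theta})$, whose only zero in the unit disc is $e^{i\mu}$. For $\mu_1\ne\mu_2$ the equation
\begin{equation}\label{eq:swap}
L(g_2,\mu_2;z)L(g_1,\mu_1;z)=L(g_2',\mu_1;z)L(g_1',\mu_2;z)
\end{equation}
determines a map $(g_1,g_2)\mapsto(g_1',g_2')$, called the \emph{swap}; see Lemma \ref{lem:swap}. Setting $z=0$ shows that it conserves $s_1+s_2$.

\begin{Definition}[The easy-axis magnet]
Each site $x\in\Z$ carries a spin $g_x\in\Sigma_\varrho$ with magnetization $S_x=s_x/\varrho\in[-1,1]$. One time step applies the swap with $(\mu_1,\mu_2)=(\alpha_-,\alpha_+)$ first to all pairs $(2j,2j+1)$ and then to all pairs $(2j-1,2j)$. The initial spins are independent and uniform. The \emph{height function} is defined by
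\[
h(x+1,t)-h(x,t)=S_x(t),\qquad h(0,t)=-J(t),
\]
where $J(t)$ is the net magnetization moved from site $-1$ to site $0$ up to time $t$.
\end{Definition}

\begin{Remark}\mbox{}
\begin{enumerate}
\item Put $z=\lambda^2$, conjugate \eqref{eq:lax} by $\operatorname{diag}(\lambda^{1/2},\lambda^{-1/2})$ and multiply by $\lambda^{-1}e^{i\theta/2}$. The result is
\[
\begin{pmatrix}\lambda^{-1}e^{(i\theta+s)/2}-\lambda e^{-(i\theta+s)/2}&e^{i\theta/2}w\\ e^{-i\theta/2}\bar w&\lambda^{-1}e^{(i\theta-s)/2}-\lambda e^{-(i\theta-s)/2}\end{pmatrix}.
\]
This is the trigonometric Lax matrix of the magnet. Up to the normalization of the anisotropy $\varrho$ and the time step $\tau$, the dynamics is the easy-axis case of \cite{KIPP}.
\item Multiply this matrix by $e^{-r/2}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, from the right on edges leaving black vertices and from the left on the others. One obtains the transition matrix of \cite[Section 2.1]{HKY} with $H=1$ and Hopf differential $e^{i\mu}$. Thus a trajectory is the extended frame of a discrete CMC surface.
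\end{enumerate}
\end{Remark}

\subsection{Diffusion}
Put
\begin{equation}\label{eq:D}
D=\frac{2\tau(\pi-\tau)}{\varrho^2}.
\end{equation}
Let $\mathsf B$ be a two-sided standard Brownian motion and $\mathsf W$ an independent standard Brownian motion.

\begin{Theorem}[Scaling limit]\label{thm:main}
As $t\to\infty$,
\[
\sqrt3\,t^{-1/4}\,h\big(\lfloor y\sqrt t\rfloor,\lfloor ut\rfloor\big)\longrightarrow\mathsf B\big(y+\sqrt{2D}\,\mathsf W(u)\big),\qquad y\in\R,\ u\ge0,
\]
in the sense of finite-dimensional distributions. The second moments converge as well.
\end{Theorem}

Define the normalized spin correlation
\[
C(j,t)=\tfrac32\,\E\big[(S_{2j}(t)+S_{2j+1}(t))(S_0(0)+S_1(0))\big].
\]
\begin{Corollary}[Heat kernel and transferred magnetization]\label{cor:main}\mbox{}
\begin{enumerate}
\item For every $\varphi\in C_c^2(\R)$,
\[
\sum_j\varphi(2j/\sqrt t)\,C(j,t)\longrightarrow\int_\R\varphi(y)\frac{e^{-y^2/4D}}{\sqrt{4\pi D}}\,dy .
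\]
\item We have $\E J(t)^2\sim\frac23\sqrt{Dt/\pi}$. The variable $t^{-1/4}J(t)$ converges in law to $3^{-1/2}(2D)^{1/4}|Z|^{1/2}Z'$, where $Z$ and $Z'$ are independent standard Gaussians.
\end{enumerate}
\end{Corollary}
The proofs are given in Section \ref{sbsc:proof}.

\section{Random extended frames with arbitrary labels}\label{sc:net}
\subsection{The stationary net}
The next two statements are proved in Appendix \ref{app:net}.

\begin{Lemma}\label{lem:swap}
Let $\mu_1\neq\mu_2$ have heights $r_1,r_2$. Then \eqref{eq:swap} has a unique solution $g_1'\in\Sigma_{r_2}$, $g_2'\in\Sigma_{r_1}$. If $g_1,g_2$ are independent and uniform, the following hold.
\begin{enumerate}
\item The matrices $g_1',g_2'$ are independent and uniform.
\item The variable $m=\rad(g_2g_1)$ has density $m/2r_1r_2$ on $[|r_1-r_2|,r_1+r_2]$. This also holds for $\mu_1=\mu_2$.
\item As $\mu_1-\mu_2\to0$, we have $g_i'-g_i\to0$ in probability, uniformly for labels in compact sets.
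\end{enumerate}
\end{Lemma}

Consider the lattice with one direction $e_\mu$ for every label $\mu$. Its vertices are the finite integer combinations $v=\sum v_\mu e_\mu$, ordered coordinatewise, and $|v|=\sum|v_\mu|$. A path is \emph{monotone} if all its steps are of the form $+e_\mu$.

\begin{Proposition}\label{prp:net}
There is a translation invariant random assignment of a matrix $g\in\Sigma_{r_\mu}$ to each edge $(v,v+e_\mu)$ with the following properties. Equation \eqref{eq:swap} holds on every face, and the edges of every monotone path are independent and uniform. The edges in a box $[v,w]$ are functions of those on any monotone path from $v$ to $w$.
\end{Proposition}

Let $T_v$ denote translation by $v$, and let $\cF_v$ be generated by the edges with both ends $\le v$. The edges in $[v,w]$ are independent of $\cF_v$. Let $h(v)$ be the sum of $s/\varrho$ along a path from $0$ to $v$. With
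\[
\bx=e_{\alpha_+}+e_{\alpha_-},\qquad\bt=e_{\alpha_+}-e_{\alpha_-},
\]
the net in the directions $\alpha_\pm$ is a trajectory of the magnet, and $h(2j,t)=h(j\bx+t\bt)$.

Let $\Phi(v,w;z)$ be the product of the matrices $L^{\pm1}$ along a path from $v$ to $w$, and put
\[
N(v,w;\zeta)=\log\frac{\|\Phi(v,w;z)\|^2}{|\det\Phi(v,w;z)|}\ \ge0,\qquad z=e^{i\zeta}.
\]
This function is subharmonic in $z$ away from the labels of $w-v$, including at the cusp. Its value at the cusp is at least $\varrho|h(w)-h(v)|$.

\subsection{Invariant lines and the Green function}
At $z=e^{i\zeta}$ an edge with label $\zeta$ has a matrix of rank one. Let $\ell^-_\zeta(v)$ be its image for the edge entering $v$, and $\ell^+_\zeta(v)$ its kernel for the edge leaving $v$. These are the top eigenline of $gg^*$ and the bottom eigenline of $g^*g$, respectively. They are independent. By Appendix \ref{app:net} they have smooth densities, bounded by $e^{2r_\zeta}$, relative to the round probability measure on $\mathbb{CP}^1$.

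By \eqref{eq:swap}, the matrix $L(e^{i\zeta})$ of any edge carries $\ell^-_\zeta$ forward, and its adjugate carries $\ell^+_\zeta$ backward.

Consider two consecutive edges $g_1,g_2$ with labels $\zeta,\mu$. Put
\[
m=\rad(g_2g_1),\qquad F(m)=\log\big(2\cosh m-2\cos(\theta_\zeta-\theta_\mu)\big).
\]
Let $\psi$ be a unit vector in the line $\ell_\zeta^-$ at the middle vertex. Then $2\cosh m=e^{r_\zeta}|g_2\psi|^2+e^{-r_\zeta}|(g_2^*)^{-1}\psi|^2$, and therefore
\begin{equation}\label{eq:face}
\log\frac{|L(g_2,\mu;e^{i\zeta})\psi|^2}{|\det L(g_2,\mu;e^{i\zeta})|}=F(m)-\tfrac12F(r_\zeta+r_\mu)-\tfrac12F(r_\zeta-r_\mu)
\end{equation}
for $\zeta\ne\mu$. Before division by the determinant, the left side is $F(m)-r_\zeta$, also for $\zeta=\mu$.

Let $\chi_{\zeta\mu}(v)=F(m)-\E F(m)$, where the two edges start at $v$. The swap preserves $g_2g_1$, so
\begin{equation}\label{eq:sym}
\chi_{\zeta\mu}(v)=\chi_{\mu\zeta}(v).
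\end{equation}
Transport of vectors in $\ell_\zeta^-$ is path independent. Hence there is a function $X_\zeta$ on the lattice with
\[
X_\zeta(0)=0,\qquad X_\zeta(v+e_\mu)-X_\zeta(v)=\chi_{\zeta\mu}(v-e_\zeta).
\]

Let $\gamma(\zeta,\mu)$ be the expectation of \eqref{eq:face}. For a measure or a vertex $\sigma$, we call $\gamma_\sigma(\zeta)=\int\gamma(\zeta,\mu)\,\sigma(d\mu)$ its \emph{drift}. If $\zeta$ is not a label of $v$, then
\[
b_\zeta(v):=X_\zeta(v)+\gamma_v(\zeta)=\log\frac{|\Phi(0,v;e^{i\zeta})\psi|^2}{|\det\Phi(0,v;e^{i\zeta})|}
\]
for a unit vector $\psi\in\ell^-_\zeta(0)$.

\begin{Lemma}\label{lem:green}
With $r_<$ and $r_>$ the smaller and the larger height, we have $\gamma(\zeta,\mu)=\sum_{k\in\Z}G_{|k|}e^{ik(\theta_\zeta-\theta_\mu)}$, where
\[
G_0=\frac{r_<^2}{3r_>},\qquad G_k=\frac{e^{-kr_>}}k\Big(1+\frac1{kr_>}\Big)\Big(\cosh kr_<-\frac{\sinh kr_<}{kr_<}\Big).
\]
In particular $\cL\gamma(\cdot,\mu)=-2\pi\delta_\mu$ and $\gamma>0$. Moreover
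\begin{equation}\label{eq:int}
\int_\Cy r^2|\gamma_\bt|=2\pi\varrho^2\tau(\pi-\tau).
\end{equation}
\end{Lemma}
\begin{proof}
Insert $F(m)=|m|-\sum_{k\ne0}|k|^{-1}e^{-|km|}e^{ik(\theta_\zeta-\theta_\mu)}$ in \eqref{eq:face} and integrate using Lemma \ref{lem:swap} (2). This gives $G_k$, which is the Green function of $-\partial_r^2+k^2+V$. Positivity follows from the maximum principle.

The function $\gamma_\bt$ is odd in $\theta$, and it is positive for $0<\theta<\pi$ by the same principle. Since $(-\partial_r^2+k^2+V)r^2=k^2r^2$, we have $\int r^2G_k(r,\varrho)\,dr=\varrho^2/k^2$ for $k\geq1$. Summing the Fourier series gives
\[
\int_0^\infty r^2\gamma_\bt\,dr=\varrho^2\big(2\pi\min(\theta,\tau)-2\theta\tau\big),\qquad 0\le\theta\le\pi,
\]
and \eqref{eq:int} follows.
\end{proof}

\subsection{Martingales and paths without drift}
Let $u_\zeta(\psi)=\E\log|\psi^+\wedge\psi|^2$, where $\psi^+$ is a unit vector with the law of $\ell^+_\zeta$. Let $U_\zeta(v)$ be the value of $u_\zeta$ on a unit vector of $\ell^-_\zeta(v)$. For an edge $e$, let $\xi_\zeta(e)$ be the increment of $X_\zeta+U_\zeta$ along $e$. We write $\xi_\zeta(e_\mu)$ for the edge $(0,e_\mu)$.

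\begin{Lemma}\label{lem:mart}
Let the heights of the edges used lie in $[r_0,R]$, and let $k<\infty$. The constants below depend only on $r_0>0$ and $k$.
\begin{enumerate}
\item Along monotone paths, $X_\zeta+U_\zeta$ is a martingale for the fields $\cF_v$.
\item We have $\|\xi_\zeta(e)\|_k+\|U_\zeta\|_\infty\le C(1+r_\zeta+R)$, and
\[
\|X_\zeta(v)\|_k\le C(1+r_\zeta+R)\sqrt{|v|}.
\]
\item If $\zeta$ is not a label of $w-v$, then $N(v,w;\zeta)-|b_\zeta(w)-b_\zeta(v)|$ is nonnegative and has $L^k$ norm at most $C(1+r_\zeta)$.
\item For all labels in a compact set there is a modulus of continuity $\omega$ with
\[
\|\xi_\zeta(e)-\xi_{\zeta'}(e)\|_2\le\omega(|\zeta-\zeta'|),\qquad\|X_\zeta(v)-X_{\zeta'}(v)\|_2\le\omega(|\zeta-\zeta'|)\sqrt{|v|}.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $L$ belong to an edge leaving $v$, and let $\psi^+$ be a unit vector in $\ell^+_\zeta$ at its end. Then $L$ and $\psi^+$ are independent, and $\operatorname{adj}(L)\psi^+$ spans $\ell^+_\zeta(v)$. Since $\psi^+\wedge L\psi=\operatorname{adj}(L)\psi^+\wedge\psi$, the quantity $\E u_\zeta(L\psi)-u_\zeta(\psi)$ does not depend on $\psi$. So $\xi_\zeta(e)$ has a constant conditional mean, which is zero by stationarity.

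(2) The bound on the densities of the lines gives $|U_\zeta|\le C(1+r_\zeta)$. We have $\log m^2\le F(m)\le m+C$, and Lemma \ref{lem:swap} (2) then bounds $\xi_\zeta$. Join $0$ and $v$ to their coordinatewise maximum by monotone paths and apply Burkholder's inequality.

(3) Normalize $\Phi$ to have determinant of modulus one. Then $\|\Phi^{-1}\|=\|\Phi\|$, which gives the lower bound. Let $\kappa(v)=|\psi^+\wedge\psi^-|$ for unit vectors $\psi^\pm\in\ell^\pm_\zeta(v)$. Writing $\Phi$ in the bases $\psi^\pm$ gives
\[
\|\Phi\|\le e^{|b_\zeta(w)-b_\zeta(v)|/2}\big(\kappa(v)^{-1}+\kappa(w)^{-1}\big).
\]
The two lines are independent, so $\|\log\kappa\|_k\le C(1+r_\zeta)$.

(4) By Lemma \ref{lem:swap} (3), the edge with label $\zeta$ entering a vertex is uniformly continuous in probability as a function of $\zeta$. So are $U_\zeta$ and $F(m)$, because $m$ is rarely small. The $L^4$ bounds turn this into continuity in $L^2$. The second estimate follows from (1).
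\end{proof}

By (4) we may choose versions that are jointly measurable in $\zeta$. For a signed measure or a density $f$ we put $X^f=\int X_\zeta\,f(d\zeta)$, and we define $\xi^f$ in the same way.

\begin{Proposition}\label{prp:nodrift}
Let $O$ be a relatively compact open subset of $\Cy'$ and $\varphi\in C_c^\infty(O)$. Let $w_n$ be vertices with $|w_n|\le Cn$ and with labels in a fixed compact set disjoint from $\overline O$. If $|\gamma_{w_n}|\le C\sqrt n$ on $O$, then
\[
\|X^{\cL\varphi}(w_n)\|_2=o(\sqrt n).
\]
\end{Proposition}
\begin{proof}
Put $Y_n(\zeta)=b_\zeta(w_n)/\sqrt n$. Its $L^1(O)$ norm is bounded in $L^4$. For rational $x$, the function
\[
u_{n,x}=n^{-1/2}N\big(0,w_n+\lfloor x\sqrt n\rfloor e_{\alpha_-};\cdot\big)
\]
is subharmonic on $O$. By Lemma \ref{lem:mart}, the $L^1(O)$ norm of $u_{n,x}-|Y_n+x\gamma(\cdot,\alpha_-)|$ tends to zero in probability.

Every subsequence has a further subsequence along which this holds almost surely for all $x$. Lemma \ref{lem:visc} then shows that, for each $K$, the integral $\int Y_n\cL\varphi$ times the indicator of $\|Y_n\|_{L^1(O)}\le K$ tends to zero. The $L^4$ bound gives $\int Y_n\cL\varphi\to0$ in $L^2$. Finally $\int\gamma_{w_n}\cL\varphi=0$.
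\end{proof}

\section{Fluctuations on the ballistic scale}\label{sc:euler}
We now show that the current of each conserved quantity $X^{\cL\varphi}$ can be replaced by the density of another one. Such a statement is called a Boltzmann--Gibbs principle; compare \cite{Doy}. The relevant velocity is
\[
\vel=\gamma_\bt/\gamma_\bx,
\]
a smooth function on $\Cy'$ with $|\vel|\le1$.

\subsection{Currents and densities}
Fix a compact band in $\Cy$ whose interior contains $\alpha_\pm$ and the supports of all test functions used. Let $d$ be a large square number and $\Lambda$ the square grid of mesh $2\pi/\sqrt d$ in the band. Its cells have area $a=4\pi^2/d$. The \emph{discretization} of a density $f$ is $a\sum_{\zeta\in\Lambda}f(\zeta)\delta_\zeta$. Atoms at $\alpha_\pm$ are left unchanged.

We work in the lattice with directions $\Lambda\cup\{\alpha_\pm\}$, and put
\[
\bs=d\,\bx+\sum_{\zeta\in\Lambda}e_\zeta,\qquad |\bs|\le Cd.
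\]
A random variable is \emph{local} if it is centered, square integrable and depends on finitely many edges of this lattice. Let $\mathbb A_n$ average over the translations $T_{j\bs+v}$ with $0\le j<n$ and $0\le v_\mu<n\bs_\mu$. For local $A$ define the seminorm
\[
\sn A=\limsup_{n\to\infty}\sqrt{nd}\,\|\mathbb A_nA\|_2 .
\]
For a kernel $R(\zeta,\mu)$ let $\chi[R]$ be the integral of $\chi_{\zeta\mu}(0)$ against the discretization of $R$ in both variables. We write $A\approx A'$ if $\sn{A-A'}\to0$ as $d\to\infty$.

\begin{Lemma}\label{lem:semi}\mbox{}
\begin{enumerate}
\item If $A$ depends on the edges in a box $[v,v+k\bs]$, then $\sn A^2\le2kd\|A\|_2^2$.
\item We have $\sn{A\circ T_v-A}=0$.
\item For continuous $R$ and $f$ we have $\sn{\chi[R]}\le C\sup|R|$ and $\sn{\chi[f\otimes\delta_{\alpha_\pm}]}\le C\sup|f|$, uniformly in $d$. Moreover
\[
\limsup_{d\to\infty}\sn{\chi[R]}\le C\sup_\mu\Big\|\int R(\zeta,\mu)\,\xi_\zeta(e_\mu)\,d\zeta\Big\|_2 .
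\]
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The translates $A\circ T_{j\bs}$ are independent when their indices differ by at least $k$.

(2) For $v=e_\mu$ the average over the box telescopes and gains a factor $1/n$. The average over $j$ contributes $O(n^{-1/2})$.

(3) By (2) we may replace $\chi_{\zeta\mu}$ by $\xi_\zeta(e_\mu)$ and translate each term. Place the terms with second label $\mu$ on the $\mu$-edge of a fixed monotone path from $0$ to $\bs$. For $\mu=\alpha_\pm$, spread them equally over $d$ such edges. We obtain a sum $\sum_e\xi^{f_e}(e)$. Its terms and all their translates by multiples of $\bs$ are orthogonal, so
\begin{equation}\label{eq:orth}
\Big[\!\!\Big[\sum_e\xi^{f_e}(e)\Big]\!\!\Big]^2\le d\sum_e\|\xi^{f_e}(e)\|_2^2 .
\end{equation}
The claims follow from Lemma \ref{lem:mart} (2) and (4).
\end{proof}

\begin{Proposition}\label{prp:BG}\mbox{}
\begin{enumerate}
\item If $R\in C_c^\infty(\Cy'\times\Cy')$ vanishes on the diagonal, then $\chi[(\cL\otimes\cL)R]\approx0$.
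\item For $\varphi\in C_c^\infty(\Cy')$ we have $\chi[\cL\varphi\otimes\bt]\approx\chi[\cL(\vel\varphi)\otimes\bx]$. Here $\bt$ and $\bx$ are regarded as atomic measures.
\end{enumerate}
\end{Proposition}
\begin{proof}
\emph{Step 1.} Let $\sigma$ be a smooth compactly supported density plus atoms at $\alpha_\pm$. Suppose that $\gamma_\sigma$ vanishes near $\supp\varphi$, so that $\sigma$ also vanishes there. We claim that
\begin{equation}\label{eq:step1}
\chi[\cL\varphi\otimes\sigma]\approx0.
\end{equation}

Multiply the discretization of $\sigma$ by $d^2$ and round to the nearest integers. This gives a vertex $w$ with $|w_\mu|\le Cd\,\bs_\mu$, so $|w|\le Cd^2$. Near $\supp\varphi$ the drift $\gamma_w$ is $O(d)$. Indeed, rounding contributes $O(d)$, and the quadrature error for a smooth compactly supported integrand is $O(1/d)$.

Proposition \ref{prp:nodrift} gives $\|X^{\cL\varphi}(w)\|_2=o(d)$. By Lemma \ref{lem:mart} (4), the same holds for the discretization $f$ of $\cL\varphi$. Lemma \ref{lem:semi} (1) with $k=O(d)$ gives $\sn{X^f(w)}=o(d^2)$. Finally $d^{-2}X^f(w)\approx\chi[\cL\varphi\otimes\sigma]$ by Lemma \ref{lem:semi} (2) and \eqref{eq:orth}. This proves \eqref{eq:step1}.

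\emph{Step 2.} We prove (1) by a locality argument modelled on Peetre's characterization of differential operators. By \eqref{eq:sym} we may assume that $R$ is symmetric. It then vanishes to second order on the diagonal. Write $R=R'+R''$ with $R'=R\,\kappa((\mu-\zeta)/\eta)$, where $\kappa$ is a smooth cutoff equal to one near $0$.

The kernel $R''$ is supported off the diagonal. So it is a $C^4$ limit of finite sums of products $\varphi\otimes\psi$ with disjoint supports. The drift of $\cL\psi$ is $-2\pi\psi$. Hence \eqref{eq:step1} and Lemma \ref{lem:semi} (3) give $\chi[(\cL\otimes\cL)R'']\approx0$.

The kernel $Q=(\cL\otimes\cL)R'$ is $O(\eta^{-2})$ and is supported in $|\zeta-\mu|\le C\eta$. For fixed $\mu$ we have $\int|Q|\,d\zeta=O(1)$. Also $\int Q\,d\zeta=O(\eta^2)$, because the Laplacian in $\zeta$ integrates to zero. Thus
\[
\limsup_d\sn{\chi[Q]}\le C\big(\eta^2+\omega(C\eta)\big).
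\]
Letting $\eta\to0$ proves (1).

\emph{Step 3.} Take $\kappa\in C_c^\infty(\Cy')$ equal to one near $\supp\varphi$. The measures $2\pi\bt+\cL(\kappa\gamma_\bt)$ and $2\pi\bx+\cL(\kappa\gamma_\bx)$ have zero drift near $\supp\varphi$. By \eqref{eq:step1}, statement (2) reduces to (1) for
\[
R=\varphi\otimes\kappa\gamma_\bt-\vel\varphi\otimes\kappa\gamma_\bx,
\]
which vanishes on the diagonal.
\end{proof}

\subsection{The covariance}
\begin{Proposition}\label{prp:cov}
For $\varphi,\varphi'\in C_c^\infty(\Cy')$ and $\alpha=\alpha_\pm$,
\[
\E\big[\xi^{\cL\varphi}(e_\alpha)\,\xi^{\cL\varphi'}(e_\alpha)\big]=4\pi\int\varphi\varphi'\,V\gamma(\cdot,\alpha).
\]
\end{Proposition}
\begin{proof}
Let $A$ be a centered function of the edges in $[v,w]$. Let $\langle A\rangle_\mu$ be the covariance of $A$ with the increment of $X_\mu+U_\mu$ from $v$ to $w$. Raising $w$ adds martingale differences, and lowering $v$ adds terms independent of $A$. So $\langle A\rangle_\mu$ does not depend on the box and is translation invariant. Applying Lemma \ref{lem:mart} (2) to $\mathbb A_nA$ gives
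\begin{equation}\label{eq:pair}
|\langle A\rangle_\alpha|\le C\sn A ,
\end{equation}
with $C$ independent of $d$.

By translation invariance and the martingale property,
\[
\langle\chi_{\zeta\zeta'}\rangle_\mu=\langle\xi_\zeta(e_{\zeta'})\rangle_\mu=\E[\xi_\zeta(e_{\zeta'})\xi_\mu(e_{\zeta'})].
\]
The left side is symmetric in $\zeta,\zeta'$, and the right side in $\zeta,\mu$. So it is symmetric in all three labels, and
\[
\Gamma(\zeta,\zeta'):=\E[\xi_\zeta(e_\alpha)\xi_{\zeta'}(e_\alpha)]=\langle\chi_{\zeta\zeta'}\rangle_\alpha=\E[F(m)\,q].
\]
In the last expression $g_1,g_2$ are consecutive edges with labels $\zeta,\zeta'$, and
\[
q=\E_\psi\big[u_\alpha(M\psi)-u_\alpha(\psi)\big]-\gamma(\alpha,\zeta)-\gamma(\alpha,\zeta').
\]
Here $M$ is the product of their two Lax matrices at $z=e^{i\alpha}$, normalized so that $|\det M|=1$, and $\psi$ has the law of $\ell^-_\alpha$.

The function $q$ is smooth in the edges and in $\zeta,\zeta'\in\Cy'$. If $\zeta=\zeta'$ and $m=0$, then $g_2=g_1^{-1}$ and $M$ is scalar, so $q=-2\gamma(\zeta,\alpha)$.

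We expand $\Gamma$ near the diagonal. Put
\begin{gather*}
\vartheta=2\cosh m-2\cosh(r_\zeta-r_{\zeta'}),\\
\varpi=2\cosh(r_\zeta-r_{\zeta'})-2\cos(\theta_\zeta-\theta_{\zeta'}),
\end{gather*}
so that $F=\log(\vartheta+\varpi)$. By \eqref{eq:cosine}, $\vartheta$ is a multiple of the squared chordal distance between two lines with smooth densities. Hence the signed measure $q\,d\mathbb P$ gives $\vartheta$ a density $P(\vartheta;\zeta,\zeta')$ that is smooth up to the ends of its interval. Lemma \ref{lem:swap} (2) gives
\[
P(0;\zeta,\zeta)=-\frac{2\gamma(\zeta,\alpha)}{4r_\zeta^2}=-\frac14V\gamma(\zeta,\alpha).
\]

Extend $P$ smoothly to negative $\vartheta$. The integral of $P\log(\vartheta+\varpi)$ starting at $\vartheta=-\varpi$ is smooth in the labels. Subtracting the part over $[-\varpi,0]$ gives, with $x=\zeta'-\zeta$,
\begin{equation}\label{eq:sing}
\Gamma=\mbox{smooth}+\tfrac12V\gamma(\zeta,\alpha)\,|x|^2\log|x|+O\big(|x|^3\,\big|\log|x|\big|\big).
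\end{equation}

By \eqref{eq:pair} and Proposition \ref{prp:BG} (1), the integral $\iint\Gamma\,(\cL\otimes\cL)R$ depends only on the restriction of $R$ to the diagonal. So we may replace $\varphi\otimes\varphi'$ by $R=(\varphi\varphi')(\zeta)\,\kappa(x/\eta)$, with $\kappa$ a cutoff equal to one near $0$. Then
\[
(\cL\otimes\cL)R=\varphi\varphi'\,\Delta_x^2\big[\kappa(x/\eta)\big]+O(\eta^{-3}).
\]
As $\eta\to0$, the smooth term of \eqref{eq:sing} contributes $O(\eta^2)$ after integration by parts, and the remainder contributes $o(1)$. The claim follows from $\Delta^2(|x|^2\log|x|)=8\pi\delta_0$.
\end{proof}

\subsection{A central limit theorem}
\begin{Theorem}\label{thm:clt}
Let $f$ be a smooth density, depending only on $r$, with compact support in $r>\varrho$. Put
\[
\varsigma_f^2=\frac1\pi\int\gamma_f^2\,|\gamma_\bt|\,V .
\]
As $t\to\infty$, the variables $t^{-1/2}X^f(\lfloor ut\rfloor\bt)$, for finitely many $u\ge0$, converge in law to $\varsigma_f\mathsf W(u)$. This holds jointly with the convergence in law of $\sqrt3\,t^{-1/4}h(\lfloor y\sqrt t\rfloor,0)$ to $\mathsf B(y)$, locally uniformly in $y$, and $\mathsf B$ is independent of $\mathsf W$.
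\end{Theorem}
\begin{proof}
All errors are measured in $L^2$.

\emph{Step 1: cutoff.} Let $\varphi=-\kappa\gamma_f/2\pi$, where $\kappa\in C_c^\infty(\Cy')$ cuts off at $r\asymp\varepsilon$, at $r\asymp1/\varepsilon$, and at distance $\asymp\varepsilon$ from $\alpha_\pm$. The function $\gamma_f$ is a multiple of $r^2$ for small $r$ and of $1/r$ for large $r$. So $f-\cL\varphi$ consists of three parts:
\begin{enumerate}
\item a part of total variation $O(\varepsilon)$ at height $\asymp\varepsilon$;
\item a part of total variation $O(\varepsilon^2)$ at height $\asymp1/\varepsilon$;
\item near each of $\alpha_\pm$, a part of total variation $O(1)$ and integral $O(\varepsilon^2)$.
\end{enumerate}
Lemma \ref{lem:mart} gives $\|X^{f-\cL\varphi}(t\bt)\|_2\le C(\varepsilon+\omega(C\varepsilon))\sqrt t$. It therefore suffices to prove the theorem for $X^{\cL\varphi}$, with variance $4\pi\int\varphi^2|\gamma_\bt|V$.

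\emph{Step 2: transport.} Let $\rho$ be a smooth probability density supported in $[-\delta,\delta]$. For $y\in\R$ and $0\le u\le1$ put
\[
f_{y,u}=\cL\big[\varphi\,\rho(y-(1-u)\vel)\big],\qquad f'_{y,u}=\cL\big[\vel\varphi\,\rho(y-(1-u)\vel)\big].
\]
Then $\partial_uf=\partial_yf'$. Define
\[
Y_k=\frac1t\sum_{x\in\Z}X^{f_{x/t,k/t}}(x\bx+k\bt),\qquad 0\le k\le t .
\]
We have $Y_t=X^{\cL\varphi}(t\bt)+O(\sqrt{\delta t})+o(\sqrt t)$. We claim that $Y_t-Y_0=o(\sqrt t)$.

Replace all densities by their discretizations. This changes $Y_t-Y_0$ by at most $\epsilon_d\sqrt t$, where $\epsilon_d\to0$ as $d\to\infty$. Taylor's formula and summation by parts in $x$ give
\begin{gather*}
Y_t-Y_0=\frac1t\sum_{k<t}\sum_xA_{x/t,k/t}\circ T_{x\bx+k\bt}+O(1),\\
A_{y,u}=X^{f_{y,u}}(\bt)-X^{f'_{y,u}}(\bx).
\end{gather*}
By Proposition \ref{prp:BG} (2), $A_{y,u}\approx0$. This is uniform in $(y,u)$, by compactness and Lemma \ref{lem:semi} (3).

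Let $n=\lfloor\eta t/d\rfloor$. The translations in $\mathbb A_n$ have size at most $C\eta t$. So applying $\mathbb A_n$ changes $Y_t-Y_0$ by at most $C\sqrt{\eta t}$, with $C$ independent of $d$. The double sum has $O(t^2)$ nonzero terms. For fixed $d$, the variables $A_{y,u}$ form a bounded subset of a finite-dimensional space. Hence
\[
\limsup_{t\to\infty}\frac{\|Y_t-Y_0\|_2}{\sqrt t}\le\epsilon_d+C\sqrt\eta+\frac C{\sqrt\eta}\sup_{y,u}\sn{A_{y,u}} .
\]
Let $d\to\infty$ and then $\eta\to0$. This proves the claim.

\emph{Step 3: the initial line.} Let $\xi^f_x$ be the sum of $\xi^f$ over the two edges at the sites $2x$ and $2x+1$ at time zero. Put
\[
\Psi(y,c)=\int_y^\infty\rho(y'-c)\,dy'-\mathbf 1_{y<0}.
\]
Summing increments in $Y_0$, and replacing $t$ by $ut$ for $u>0$, we obtain
\begin{equation}\label{eq:lin}
X^{\cL\varphi}(\lfloor ut\rfloor\bt)=\sum_x\xi_x^{\cL[\varphi\Psi(x/ut,\vel)]}+O(\sqrt{\delta t})+o(\sqrt t).
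\end{equation}

The summands are martingale differences with bounded fourth moments. They are built from a stationary ergodic sequence. To see this, note that $\gamma_\bx>0$. So the normalized holonomy from $-n\bx$ to $0$ stretches $\ell^-_\zeta(-n\bx)$ by a factor tending to infinity in probability. Its top image direction therefore converges to $\ell^-_\zeta(0)$, which is thus a function of the independent initial spins.

By the ergodic theorem and Proposition \ref{prp:cov}, the sum of the conditional covariances in \eqref{eq:lin} for two times $u,u'$, divided by $t$, converges to
\[
4\pi\int_\Cy\varphi^2V\gamma_\bx\int_\R\Psi(y/u,\vel)\Psi(y/u',\vel)\,dy .
\]
As $\delta\to0$, the inner integral tends to $\min(u,u')|\vel|$, and $|\vel|\gamma_\bx=|\gamma_\bt|$.

The $S_x(0)$ are martingale differences in the same filtration, with variance $1/3$. Only $O(\sqrt t)$ of them enter $h(\lfloor y\sqrt t\rfloor,0)$. After normalization, their cross variation with \eqref{eq:lin} is therefore $O(t^{-1/4})$.

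A martingale array that satisfies Lindeberg's condition, and whose conditional variance converges in probability to a constant, has a Gaussian limit \cite[Corollary 3.1]{HH}. Apply this to linear combinations, use Donsker's theorem for tightness in $y$, and let $\delta\to0$.
\end{proof}

\section{The frozen pattern}\label{sc:frozen}
Throughout this section $t$ is large, $\Theta=t^{1/100}$ and $K=\lfloor\frac12\log^2t\rfloor$. Let $A_j$ be the band $j\le r\le j+1$, and let $\avg_j$ denote the mean over $A_j$. Let $f_j$ be the translate to $A_j$ of a fixed smooth probability density depending only on $r$. By Lemma \ref{lem:green},
\[
\gamma_\bx=\frac{2\varrho^2}{3r}+O(e^{-r}),\qquad\gamma_\bt=O(e^{-r})\qquad(r\to\infty).
\]
We measure the displacement of the pattern at height $j$ by
\[
M_j(v)=\frac{\int b_\zeta(v)f_j(\zeta)\,d\zeta}{\int\gamma_\bx f_j}.
\]

\subsection{Contraction towards the cusp}
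\begin{Proposition}\label{prp:frozen}
There are constants $k_0,c,C>0$ with the following property. Let $k_0\le k\le K$. Let $v$ be a vertex with $|v|=O(t)$ whose labels have heights in $[\varrho,k-1]$, and put $\sigma=\Theta^3+\avg_kN(0,v)$. Outside an event of probability $O(t^{-100})$, there is an integer $x_*$ with $|x_*|\le Ck\sigma$ such that
\begin{gather}
\varrho\,|h(v)-h(x_*\bx)|\le\Theta^3,\label{eq:fr1}\\
|x_*-M_j(v)|\le Cj\big(e^{-c(j-k)}\sigma+\Theta^3+\Theta\sqrt{|x_*|}\big),\quad k\le j\le K+1.\label{eq:fr2}
\end{gather}
\end{Proposition}
\begin{proof}
Write $u_x=N(v,x\bx;\cdot)$. By Lemma \ref{lem:mart} and Markov's inequality with a high moment, the following hold outside an event of probability $O(t^{-100})$, for all $k\le j\le\log^2t$ and $|x|,|x'|\le t^2$:
\begin{equation}\label{eq:good}
\begin{gathered}
\avg_j\big|u_x-|b_\zeta(x\bx)-b_\zeta(v)|\big|\le\Theta,\\
\avg_j|X_\zeta(x\bx)-X_\zeta(x'\bx)|\le\Theta\sqrt{|x-x'|}.
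\end{gathered}
\end{equation}
Each edge of $v$ contributes at most $Ck$ to $N$ on $A_k$, so $\sigma\le t^{3/2}$. The functions $u_x$ are subharmonic above height $k-1$, including at the cusp. Hence their circle means do not increase with the height.

\emph{One step.} We show that there is an integer $I$ with the following property. If $\avg_ju_x\le\sigma'$ and $\Theta^3\le\sigma'\le t^{3/2}$, then some $x'$ with $|x'-x|\le Cj\sigma'$ satisfies $\avg_{j+I}u_{x'}\le\sigma'/2$. We take $k_0\ge I$. The constants in this step do not depend on $I$.

The Poisson inequality gives $u_x\le3\sigma'$ for $r\ge j+2$. So $y=b_\zeta(x\bx)-b_\zeta(v)$ satisfies $|y|\le3\sigma'$ there. Choose $x_1=x+O(j\sigma')$ such that
\[
3\sigma'\le(x_1-x)\gamma_\bx\le C\sigma'\qquad\mbox{for }j+2\le r\le j+I+1 .
\]
Then $y+(x_1-x)\gamma_\bx\ge0$ on these bands. Since $\Theta\sqrt{j\sigma'}=o(\sigma')$, the estimates \eqref{eq:good} give
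\begin{equation}\label{eq:ux1}
\avg_i\big|u_{x_1}-y-(x_1-x)\gamma_\bx\big|=o(\sigma'),\qquad j+2\le i\le j+I.
\end{equation}

In particular, $u_{x_1}$ has circle mean at most $C\sigma'$ at height $j+3$. By Lemma \ref{lem:osc}, there are an index $i\in[j+4,j+I]$ and a number $c_1\in[0,C\sigma']$ with $\avg_i|u_{x_1}-c_1|\le C\sigma'/I$.

Choose $x'$ so that $(x_1-x')\,2\varrho^2/3i=c_1+O(1)$. On $A_i$ we then have $(x_1-x')\gamma_\bx=c_1+O(\sigma'/j)+O(1)$. Subtracting this from \eqref{eq:ux1} and using \eqref{eq:good} gives
\[
\avg_iu_{x'}\le C\sigma'/I+o(\sigma').
\]
For large $I$ this is at most $\sigma'/2$, and the same bound holds on $A_{j+I}$.

\emph{Iteration.} Start with $x_0=0$ at height $k$. We obtain integers $x_n$ with
\[
\avg_{k+nI}u_{x_n}\le2^{-n}\sigma,\qquad|x_{n+1}-x_n|\le C(k+nI)2^{-n}\sigma .
\]
Stop when $2^{-n}\sigma<\Theta^3$, which takes $O(\log t)$ steps. Call the last point $x_*$, and put $x_n=x_*$ afterwards. Then $|x_*|\le Ck\sigma$. The value of $u_{x_*}$ at the cusp is at most $\Theta^3$, which gives \eqref{eq:fr1}.

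For $n=\lfloor(j-k)/I\rfloor$ we have $\avg_ju_{x_n}\le2^{-n}\sigma+\Theta^3$. By \eqref{eq:good},
\[
|x_n-M_j(v)|\le Cj\big(2^{-n}\sigma+\Theta^3+\Theta\sqrt{|x_n|}\big).
\]
Together with $|x_*-x_n|\le Cj2^{-n}\sigma$, this gives \eqref{eq:fr2}.
\end{proof}

\begin{Lemma}\label{lem:tail}
There are $j_0,c,C>0$ such that, for $j_0\le j\le K$,
\[
\|M_K(t\bt)-M_j(t\bt)\|_2\le Ce^{-cj}\sqrt t+Ct^{2/5}.
\]
\end{Lemma}
\begin{proof}
We estimate $M_{j+1}-M_j$. Put $k=\lfloor j/2\rfloor$. Let $\kappa(r)$ be a smooth cutoff which vanishes for $r\le k-2$ and equals one for $r\ge k-1$. The density $-\cL(t\kappa\gamma_\bt)/2\pi$ is supported in $A_{k-2}$ and has drift $t\kappa\gamma_\bt$. It is $O(te^{-k})$, and so are its derivatives.

Discretize it on a grid of mesh $\asymp t^{-1/8}$ and round to integers. As in Step 1 of Proposition \ref{prp:BG}, this gives a vertex $w$ with
\[
|w|\le C(te^{-k}+t^{1/4}),\qquad|\gamma_w-t\gamma_\bt|\le Ct^{1/3}\quad\mbox{for }r\ge k .
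\]

Let $v=t\bt-w$. Its drift is $O(t^{1/3})$ for $r\ge k$. By Lemma \ref{lem:mart}, the variable $\sigma$ of Proposition \ref{prp:frozen} satisfies $\|\sigma\|_2\le Ck\sqrt t$. Apply \eqref{eq:fr2} at $j$ and $j+1$. On the exceptional event use the $L^4$ bounds of Lemma \ref{lem:mart}. After decreasing $c$, we get
\[
\|M_{j+1}(v)-M_j(v)\|_2\le Ce^{-cj}\sqrt t+Ct^{3/10}.
\]

For $i=j,j+1$, the difference $M_i(t\bt)-M_i(v)$ has the law of $M_i(w)$. Its mean is $O(jt^{1/3})$, because $\int\gamma_\bt f_i=0$. Its standard deviation is at most $Cj^2\sqrt{|w|}$. Adding these bounds and summing over $j$ proves the lemma.
\end{proof}

\subsection{Proofs of the main results}\label{sbsc:proof}
\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
Changing the site by one changes $h$ by at most one, so we consider even sites. Let $v=x\bx+t\bt$ with $x=O(\sqrt t)$. Apply Proposition \ref{prp:frozen} with $k=k_0$ and $j=K$. Since $\sigma=O(t)$, outside the exceptional event we have
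\begin{gather*}
h(v)=h(2x_*,0)+O(\Theta^3),\\
|x_*-M_K(v)|\le C\Theta^4+C\Theta^2\sqrt{|M_K(v)|}.
\end{gather*}
By Lemma \ref{lem:mart}, $M_K(v)=x+M_K(t\bt)+O(K^2t^{1/4})$ in $L^2$. Put $x_*=0$ on the exceptional event. Lemma \ref{lem:tail} then gives, for each fixed $j\ge j_0$,
\begin{equation}\label{eq:xstar}
\limsup_{t\to\infty}t^{-1/2}\,\|x_*-x-M_j(t\bt)\|_2\le Ce^{-cj}.
\end{equation}
The same holds with $\lfloor ut\rfloor$ in place of $t$, for each $u>0$.

Since $\int\gamma_\bt f_j=0$, we have $M_j(t\bt)=X^{f_j}(t\bt)/\int\gamma_\bx f_j$. The formula for $G_0$ shows that $\gamma_{f_j}/\int\gamma_\bx f_j$ equals $r^2/2\varrho^2$ for $r\le j$, and is at most that everywhere. By Theorem \ref{thm:clt}, the limiting variance of $2M_j(t\bt)/\sqrt t$ therefore tends, as $j\to\infty$, to
\[
\frac4\pi\int\Big(\frac{r^2}{2\varrho^2}\Big)^2|\gamma_\bt|\,\frac2{r^2}=\frac2{\pi\varrho^4}\int r^2|\gamma_\bt|=2D .
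\]
The last equality is \eqref{eq:int}.

Thus, for finitely many points $(y,u)$, the corresponding variables $2x_*/\sqrt t$ converge to $y+\sqrt{2D}\,\mathsf W(u)$. They do so jointly with the initial height profile, whose limit $\mathsf B$ is continuous and independent of $\mathsf W$. This proves the convergence in law.

By \eqref{eq:xstar}, $\|x_*\|_2\le C\sqrt t$. For $p\ge1$ we have $|x_*|\le p^{7/4}\sqrt t$, except with probability $Cp^{-7/2}$. On that range of sites the initial height exceeds $pt^{1/4}$ with probability at most $Ce^{-cp^{1/4}}$. On the exceptional event $|h(v)|\le Ct$. Hence $t^{-1/4}h(v)$ is bounded in $L^3$, and the second moments converge.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:main}}]
Statement (2) is the case $y=0$, $u=1$ of the theorem.

For (1), put $Q_j=\E h(2j,t)^2$. Translation invariance gives
\[
Q_{j+1}-2Q_j+Q_{j-1}=\tfrac43C(j,t).
\]
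If $2j/\sqrt t\to y$, then $Q_j/\sqrt t\to\frac13\E|y+\sqrt{2D}Z|$, and these ratios are bounded for $y$ in compact sets. The second derivative of $\E|y+\sqrt{2D}Z|$ is twice the Gaussian density of variance $2D$. Summing by parts twice proves (1).
\end{proof}

\section{Summary and open questions}
We have shown that the magnetization profile is carried rigidly by a Brownian motion whose variance is given by \eqref{eq:D}. The complex labels of \cite{HKY} supplied both the conserved quantities and the auxiliary paths without drift. The limit law confirms the picture of \cite{GV,GMVK} for this model.

The theorem concerns the classical magnet in discrete time, at infinite temperature and zero magnetization. We have not treated the Hamiltonian limit $\tau\to0$, finite temperature or the quantum chain. The convergence in Corollary \ref{cor:main} (1) is weak convergence. A pointwise limit for $C(j,t)$, and the convergence of the Green--Kubo sum to $D$, remain open.

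\appendix
\section{Proofs of Lemma \ref{lem:swap} and Proposition \ref{prp:net}}\label{app:net}
We first prove Lemma \ref{lem:swap}. Put
\[
g=g_2g_1,\qquad H=g^*g,\qquad P=g_1^*g_1,\qquad\epsilon_i=e^{-i\theta_i}.
\]
The coefficients of $z^0$ and $z^2$ in \eqref{eq:swap} both say that $g_2'g_1'=g$. With $P'=(g_1')^*g_1'$, the coefficient of $z$ says that
\[
\epsilon_1HP^{-1}+\epsilon_2P=\epsilon_2H(P')^{-1}+\epsilon_1P' .
\]
In an orthonormal basis where $H=\operatorname{diag}(e^m,e^{-m})$, a solution is
\begin{equation}\label{eq:Pprime}
P'_{11}=e^mP_{22},\qquad P'_{22}=e^{-m}P_{11},\qquad P'_{12}=\frac{\epsilon_2-\epsilon_1e^m}{\epsilon_1-\epsilon_2e^m}\,P_{12}.
\end{equation}
The fraction has modulus one, and its denominator vanishes only if $\mu_1=\mu_2$. So $P'$ is positive with determinant one, and it determines $g_1'$ by Cholesky factorization. We have $\tr P'=\tr HP^{-1}=2\cosh r_2$ and $\tr H(P')^{-1}=2\cosh r_1$, as required.

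The solution is unique, because the kernel of the product at $z=e^{i\mu_2}$ is the bottom eigenline of $P'$.

If $\mu_1=\mu_2$ and $m>0$, then $\tr P=\tr HP^{-1}$, and \eqref{eq:Pprime} gives $P'=P$. Statement (3) therefore follows from continuity and (2).

For (1) and (2), call $g\in\Sigma_r$ \emph{round} if the law of $g^*g$ is ${\rm SU}_2$-invariant. Then $(g^*g)_{11}=e^s$ is uniformly distributed on $[e^{-r},e^r]$. So the uniform law has density $e^{-s}\sinh r/r$ relative to the round law. Since $(gg^*)_{22}=e^{-s}$, the top eigenline of $gg^*$ likewise has density $e^{s}\sinh r/r$.

Let $\psi^-$ and $\psi^+$ be unit vectors in the top eigenline of $g_1g_1^*$ and the bottom eigenline of $g_2^*g_2$. Then
\begin{equation}\label{eq:cosine}
2\cosh m=2\cosh(r_1-r_2)+4\sinh r_1\sinh r_2\,|\psi^-\wedge\psi^+|^2 .
\end{equation}
For independent round $g_1,g_2$, the law of $(P,H)$ is ${\rm SU}_2$-invariant, and $\cosh m$ is uniformly distributed. Thus the law of $H$ is symmetric in $r_1,r_2$. Given $H$, the matrix $P$ is uniform on a circle, and \eqref{eq:Pprime} maps this circle isometrically to the corresponding circle for $P'$. So the swap preserves the round laws.

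The uniform laws differ from the round laws by the factor
\[
\frac{\sinh r_1\sinh r_2}{r_1r_2}\,e^{-s_1-s_2},
\]
which the swap preserves. This proves (1). The spherical mean of $e^{-s_1-s_2}$ given $m$ is $m/\sinh m$, which proves (2). \hfill$\Box$

\medskip
We now prove Proposition \ref{prp:net}. Put independent uniform matrices on one monotone path through a box, and let $\Pi(z)$ be the product of their Lax matrices. Almost surely $\Pi(e^{i\mu})\ne0$ for every label $\mu$ of the box. Indeed, the kernel of each factor of rank one has a density and is independent of the earlier factors.

A right factor of $\Pi$ with label $\mu$ is then determined by $\ker\Pi(e^{i\mu})$. By induction, $\Pi$ has at most one factorization for each order of the labels. Swaps produce one, and by Lemma \ref{lem:swap} its factors are independent and uniform.

Two monotone paths through a vertex $v$ are related by swaps that do not move $v$. So the partial product up to $v$ is independent of the path. This defines all edges of the box, and \eqref{eq:swap} holds on its faces. The resulting laws are consistent under restriction and translation, and Kolmogorov's extension theorem applies. \hfill$\Box$

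\section{Subharmonic functions}\label{app:sub}
We use the fact that a sequence of nonnegative subharmonic functions, bounded in $L^1$, has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function \cite[Theorem 4.1.9]{Hor}.

\begin{Lemma}\label{lem:visc}
Let $\gamma$ be positive, bounded and smooth on a relatively compact open set $O\subset\Cy$, with $\cL\gamma=0$. Let $Y_n$ be bounded in $L^1(O)$. Suppose that for each rational $x$ there are subharmonic functions $u_{n,x}\ge0$ with $u_{n,x}-|Y_n+x\gamma|\to0$ in $L^1(O)$. Then $\int Y_n\cL\varphi\to0$ for every $\varphi\in C_c^\infty(O)$.
\end{Lemma}
\begin{proof}
Any subsequence has a further subsequence along which all the functions $|Y_n+x\gamma|$ converge, in $L^1_{\rm loc}$ and almost everywhere, to subharmonic functions. Since
\[
2\gamma Y_n=|Y_n+\gamma|^2-|Y_n|^2-\gamma^2,
\]
the $Y_n$ converge almost everywhere to some $Y$. They also converge in $L^1_{\rm loc}$, because $|Y_n|$ does. It suffices to show that $\cL Y=0$.

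The function $|Y|$ is subharmonic, hence locally bounded. For large $x$, both $x\gamma+Y$ and $x\gamma-Y$ are therefore locally subharmonic. So $\Delta Y$ is locally bounded, and $Y$ is continuous.

Given a point, choose $x$ so that $Y+x\gamma$ is positive and arbitrarily small there. Near that point,
\[
0\le\Delta(Y+x\gamma)=\cL Y+V(Y+x\gamma).
\]
Hence $\cL Y\ge0$. The same argument for $-Y$ gives $\cL Y\le0$.
\end{proof}

\begin{Lemma}\label{lem:osc}
Let $u\ge0$ be subharmonic near $\{r\ge j\}$ and at the cusp, with circle means $\bar u(r)$. Then
\[
\sum_{i\ge j+1}\avg_i|u-\bar u(i)|\le C\,\bar u(j).
\]
\end{Lemma}
\begin{proof}
The function $\bar u$ is nonnegative and nonincreasing. So it suffices to bound the integral of $|u-\bar u(r)|$ over $r\ge j+1$.

Put $p=r-j$. By the Poisson--Jensen formula, $u=u_0-\int G\,d\nu$, where $u_0\ge0$ is harmonic, $\nu\geq0$, and
\[
G=\min(p,p')+\sum_{n\ge1}\frac{e^{-n|p-p'|}-e^{-n(p+p')}}n\cos n(\theta-\theta').
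\]
Evaluating at the cusp gives $\int p'\,d\nu\le\bar u(j)$. For $p\ge1$ we have $|u_0-\bar u(j)|\le Ce^{-p}\bar u(j)$. By Parseval's identity, the integral of the modulus of the series over $p\ge1$ is at most $C\min(1,p')$. The lemma follows.
\end{proof}

\end{document}
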